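\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\proj}{pr}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Sol}{Sol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{step}{Step}

\begin{document}

\title{A short proof of the CSP dichotomy theorem\\ for infinite languages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Constraint Satisfaction Problem over a finite or infinite set of relations on a finite domain is tractable if these relations have a weak near-unanimity polymorphism, and is NP-complete if they do not. We give a short proof of this theorem that does not assume the case of finite languages. The algorithm is a variant of Bulatov's. The new part is the proof of its correctness: we single out \emph{stable} elements in every domain and use them to build a solution greedily.
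\end{abstract}

\section{Introduction}

An instance of the \emph{Constraint Satisfaction Problem (CSP)} is a triple $\langle\mathbf X,\mathbf D,\mathbf C\rangle$ consisting of
\begin{itemize}
\item a finite set $\mathbf X$ of variables,
\item a family $\mathbf D$ of finite domains $D_x$, one for each $x\in\mathbf X$,
\item a finite set $\mathbf C$ of constraints $((x_1,\dots,x_s),\rho)$, where the relation $\rho\subseteq D_{x_1}\times\dots\times D_{x_s}$ is given by the list of its tuples.
\end{itemize}
A \emph{solution} gives each variable a value from its domain so that every constraint holds. Let $\Gamma$ be a set of finitary relations on a finite set $A$, called a \emph{constraint language}. The problem $\CSP(\Gamma)$ asks whether an instance with all domains equal to $A$ and all relations in $\Gamma$ has a solution.

An operation $w$ of arity at least two is a \emph{weak near-unanimity operation (WNU)} if the value $w(x,\dots,x,y,x,\dots,x)$ does not depend on the position of $y$. We prove the following theorem, in the form stated by Zhuk~\cite{ZhukInfinite}.

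\begin{thm}\label{main}
Let $\Gamma$ be a finite or infinite set of relations on a finite set $A$. If some WNU preserves $\Gamma$, then $\CSP(\Gamma)$ is solvable in polynomial time. Otherwise $\CSP(\Gamma)$ is NP-complete.
\end{thm}

Feder and Vardi~\cite{FV} conjectured the dichotomy for finite languages. Hardness follows from \cite{BJK,MM}, and tractability was proved independently by Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk}. Bulatov's algorithm handles infinite languages. Zhuk adapted his algorithm to them in~\cite{ZhukInfinite}, relying on the main inductive theorems of his earlier proof. Both authors later simplified their arguments \cite{BulatovSimplified,ZhukSimplified}, but each argument still needs a long theory: coloured graphs and separation of congruences in one, crucial instances and expanded coverings in the other. The two approaches are compared in~\cite{SMB}.

Our proof needs neither theory. It rests on three properties of stable elements, collected in Theorem~\ref{stable}. They imply that a stable tuple which satisfies the binary projections of a relation can miss the relation only for a linear reason. These linear reasons are divided into types by centralizers. The algorithm solves one subinstance for each type, and we show that a value chosen to suit its own type suits all the others. Apart from the hardness result and the algorithm for Maltsev constraints, we quote only general facts about finite algebras; see Section~\ref{Known}.

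Many ideas are borrowed. The design of the algorithm is Bulatov's, and its retraction step goes back to Mar\'oti~\cite{Maroti}. Chains of reductions, centers and bridges come from Zhuk; Theorem~\ref{stable} and Lemma~\ref{link} are pointwise relatives of his results on intersections and linkedness in~\cite{ZhukSimplified}. Brady~\cite{Brady} introduced stable subalgebras and their closure properties for algebras of bounded width, and we adapt that notion to allow affine quotients. Lemma~\ref{critical} is modelled on the description of critical relations by Kearnes and Szendrei~\cite{KS}. The connection between bridges and centralizers was worked out by Willard~\cite{Willard}. Greedy extension is the classical method for majority constraints~\cite{JCC}. Our contribution is the direct proof of Theorem~\ref{stable} and the argument of Section~\ref{Building}.

Section~\ref{Definitions} fixes the terminology, Section~\ref{Algorithm} describes the algorithm, and Section~\ref{Correctness} proves that it is correct.

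\section{Definitions}\label{Definitions}

\textbf{Algebras.}
All algebras are finite and idempotent, and one letter denotes both an algebra and its universe. Fix $N\ge1$ and $m\ge2$. Let $\mathcal K$ be the finite set of all algebras $(D;w)$ with $D\subseteq\{1,\dots,N\}$ and $w$ an $m$-ary idempotent WNU. Up to renaming elements, $\mathcal K$ is closed under subalgebras and quotients. Let $\mathcal V$ be its closure under finite products, subalgebras and quotients.

Until Section~\ref{Final}, a \emph{relation} is a subuniverse of a finite product of algebras from $\mathcal V$. Conjunction, existential quantification and fixing values turn relations into relations. A relation is \emph{subdirect} if it projects onto every coordinate algebra.

\textbf{Forks and linked elements.}
We view a subdirect relation $\rho\le B\times C$ as a bipartite graph and put $\rho[c]=\{b\mid(b,c)\in\rho\}$. A \emph{fork in $B$} is a pair of distinct elements of $B$ with a common neighbour. If there is none, $\rho$ is the graph of a surjective homomorphism $C\to B$. Two vertices are \emph{linked} if a path joins them, and $\rho$ is \emph{linked} if the graph is connected. Being linked is a congruence on $B$, nonzero exactly when there is a fork in $B$. For higher arities, a fork at a coordinate is a fork between this coordinate and the projection onto the others.

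\textbf{Critical tuples.}
Let $\rho\le B_1\times\dots\times B_n$ be subdirect, with all $|B_i|>1$. A tuple $a\notin\rho$ is \emph{critical} for $\rho$ if, for every $i$ and every nonzero congruence $\beta$ of $B_i$, changing $a_i$ within its $\beta$-class can give a tuple of $\rho$. Then $a$ is also critical for every larger relation that omits it.

\textbf{Centralizers.}
For a reflexive relation $E\le B^2$, let $\zeta(E)$ consist of the pairs $(b,b')$ such that
$$t(b,\bar u)=t(b,\bar v)\iff t(b',\bar u)=t(b',\bar v)$$
for all terms $t$ and all tuples $\bar u,\bar v$ with $(u_i,v_i)\in E$. This equivalence is preserved by unary polynomials, so it is a congruence. A congruence $\mu$ is \emph{abelian} if $\mu\subseteq\zeta(\mu)$, and an algebra is abelian if its full congruence is.

An algebra $B$ is \emph{subdirectly irreducible} if it has a least nonzero congruence $\mu_B$, the \emph{monolith}. We then put $\zeta_B=\zeta(\mu_B)$. Such an algebra is called \emph{linear} if $\mu_B$ is abelian, and \emph{central} if $\zeta_B=B^2$. A subdirect relation $\rho\le B_1\times B_2$ \emph{aligns} congruences $\theta_1,\theta_2$ if
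$$(b_1,b_1')\in\theta_1\iff(b_2,b_2')\in\theta_2\qquad\text{for all }(b_1,b_2),(b_1',b_2')\in\rho.$$

\textbf{Absorption.}
We use only ternary absorption. A nonempty subuniverse $C$ \emph{absorbs} $B$ if some ternary term operation takes values in $C$ whenever two of its arguments are in $C$. Absorption passes to images and preimages under surjective homomorphisms, and to nonempty intersections with subalgebras.

\textbf{Maltsev domains.}
Take the term $d_0$ from Theorem~\ref{HM}(1). Put $M=N!$, so that the $M$-th power of any self-map of a set of size at most $N$ is idempotent. With $r_v(u)=d_0(u,v,v)$ and $l_v(u)=d_0(v,v,u)$, define
$$d(u,v,u')=d_0\bigl(r_v^{M-1}(u),\,v,\,l_v^{M-1}(u')\bigr).$$
Then $d(u,v,v)=r_v^M(u)$ and $d(v,v,u)=l_v^M(u)$. So in every $D\in\mathcal K$ the maps $u\mapsto d(u,v,v)$ and $u\mapsto d(v,v,u)$ are idempotent, and they fix $u$ whenever an abelian congruence relates $u$ and $v$. We call $D$ \emph{Maltsev} if all these maps are the identity. Subalgebras and quotients inherit this property.

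\textbf{CSP instance.}
Domains belong to $\mathcal K$, and no variable occurs twice in one constraint. An instance is \emph{$(2,3)$-minimal} if the following hold.
\begin{itemize}
\item It has a unary constraint $D_x$ for each $x$ and a constraint $((x,y),\rho_{xy})$ for all $x\ne y$. We write $\rho_{xx}$ for the equality relation on $D_x$.
\item Every constraint is subdirect, and its projection onto any two of its variables $x,y$ is $\rho_{xy}$.
\item $\rho_{xy}\subseteq\rho_{xz}\circ\rho_{zy}$ for all $x,y,z$.
\end{itemize}

\textbf{Factors.}
Let $\Theta$ be $(2,3)$-minimal. A \emph{factor} of a variable $x$ is a pair $q=(x,\sigma)$, where $\sigma$ is a congruence of $D_x$ and $D_q=D_x/\sigma$ is subdirectly irreducible. We write $\mu_q,\zeta_q$ for $\mu_{D_q},\zeta_{D_q}$, and call $q$ linear or central if $D_q$ is. A factor $(x,\sigma')$ is \emph{below} $(x,\sigma)$ if $\sigma'\supsetneq\sigma$. A set of factors is \emph{closed} if it contains all factors below its members.

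For factors $q$ of $x$ and $q'$ of $x'$, let $\rho_{qq'}$ be the image of $\rho_{xx'}$ in $D_q\times D_{q'}$. These relations are subdirect and satisfy $\rho_{qq'}\subseteq\rho_{qp}\circ\rho_{pq'}$. The constraint \emph{joining} $q$ and $q'$ is $\rho_{xx'}$, or the unary constraint $D_x$ if $x=x'$.

For a closed set $U$, the instance $\Theta_U$ has variables $q\in U$ with domains $D_q$. Each constraint of $\Theta$ is replaced by its image on those factors of its variables that lie in $U$. The solution set of $\Theta_U$ is denoted by $\Sol(U)$.

A tuple $a\in\prod_{q\in U}D_q$ is \emph{consistent} if $(a_q,a_{q'})\in\rho_{qq'}$ for all $q,q'\in U$. A relation $P\le\prod_{q\in U}D_q$ is \emph{exact} if $\proj_{q,q'}P=\rho_{qq'}$ for all $q,q'\in U$, and $U$ is \emph{exact} if $\Sol(U)$ is. All tuples of $\Sol(U)$ are consistent, so closed subsets of an exact set are exact.

\textbf{Types.}
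Linear factors $q,q'$ have the same \emph{type} if $\rho_{qq'}$ aligns $\zeta_q$ and $\zeta_{q'}$. This is an equivalence relation, because $\rho_{qq'}\subseteq\rho_{qp}\circ\rho_{pq'}$. The factors of one type are either all central or all non-central. For a type $\tau$, let $U_\tau$ be the least closed set containing all factors of type $\tau$.

\section{Algorithm}\label{Algorithm}

The algorithm follows~\cite{Bulatov}, with three changes.
\begin{enumerate}
\item The subinstances it solves are the $\Theta_{U_\tau}$, which are defined by centralizers alone.
\item Only binary projections of their solution sets are checked.
\item The recursion ends at Maltsev domains instead of domains with few subpowers.
\end{enumerate}
No constraint relation ever gains tuples, so unbounded arities cause no difficulty.

The \emph{level} of an instance is the largest size of a non-Maltsev domain in it, or $0$ if there is none. We solve instances of level at most $k$ by recursion on $k$. For $k>0$, a domain is \emph{large} if it is not Maltsev and has exactly $k$ elements. Passing to a proper subalgebra or a proper quotient of a domain never produces a large domain.

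\subsection{Auxiliary procedures}\label{Auxiliary}

\textbf{Maltsev instances.}
Suppose the level is $0$. By idempotence, every domain embeds in the product of all Maltsev members of $\mathcal K$. The term $d$ is a Maltsev operation on this fixed algebra, so Theorem~\ref{Complexity}(1) solves the instance.

\textbf{Providing $(2,3)$-minimality.}
Add the missing unary and binary constraints as full relations. Then delete tuples and domain elements that violate the definition, until nothing changes or some relation becomes empty. This standard procedure takes polynomial time, keeps all solutions, and replaces domains and relations by subuniverses.

\textbf{Solving the subinstance of a type.}
Suppose $\Theta$ is $(2,3)$-minimal and has no large central domain. We solve $\Theta_{U_\tau}$, possibly with some values fixed, by calls of level less than $k$.

A factor in $U_\tau$ that is not of type $\tau$ lies below another factor, so its domain is not large. If $\tau$ is central, the factors of type $\tau$ do not have large domains either, and one call suffices. If $\tau$ is not central, fix a factor $q_0$ of type $\tau$. Choosing a class of $\zeta_{q_0}$ for $q_0$ confines every factor $q$ of type $\tau$ to one class of $\zeta_q$, which is a proper subalgebra of $D_q$. So at most $N$ calls suffice.

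\textbf{Retraction.}
Let $L$ be the set of variables with large central domains. Obtain $\Theta'$ from $\Theta$ by factoring $D_z$ by its monolith for each $z\in L$. Let $s$ be a solution of $\Theta'$, and let $f(u,v)$ be one of the terms $d(u,v,v)$ and $d(v,v,u)$. For every variable $z$ define
$$e_z\colon D_z\to D_z,\qquad e_z(u)=f(u,s_z),$$
using any representative of the class $s_z$ when $z\in L$. The representative does not matter. Indeed, if $(v,v')\in\mu_{D_z}$, then $f(v,v)=v=f(v,v')$, and centrality gives $f(u,v)=f(u,v')$ for all $u$.

The maps $e_z$ are idempotent, and they are the identity on Maltsev domains. Every constraint relation $\rho$ contains a tuple $r$ whose image in $\Theta'$ agrees with $s$. Applying the maps $e_z$ coordinatewise to $u\in\rho$ gives $e(u)=f(u,r)\in\rho$.

To \emph{retract} $\Theta$, replace each $(D_z;w)$ by $(e_z(D_z);e_z\circ w)\in\mathcal K$ and each $\rho$ by $e(\rho)\subseteq\rho$. The new operations preserve the new relations. The new instance has a solution if and only if $\Theta$ has one. Each domain either stays the same algebra or shrinks to fewer than $k$ elements.

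\subsection{Main part}

Suppose first that $\Theta$ has no large central domain. The next three steps preserve this property and the solution set.

\begin{step}\label{StepMin}
Make $\Theta$ $(2,3)$-minimal. If a relation becomes empty, answer ``no''.
\end{step}

\begin{step}\label{StepTypes}
For every type $\tau$ and all $q,q'\in U_\tau$, compute $\proj_{q,q'}\Sol(U_\tau)$. If it differs from $\rho_{qq'}$, delete from the constraint joining $q$ and $q'$ all tuples whose image is outside this projection, and return to Step~\ref{StepMin}.
\end{step}

Now every $U_\tau$ is exact, and Theorem~\ref{solution} justifies the next step.

\begin{step}\label{StepYes}
Answer ``yes''.
\end{step}

By fixing variables one at a time, Steps~\ref{StepMin}--\ref{StepYes} can also find a solution. An arbitrary instance of level at most $k$ is treated as follows.

\begin{step}\label{StepStart}
If there is no large central domain, run Steps~\ref{StepMin}--\ref{StepYes} and stop. Otherwise form $L$ and $\Theta'$ as above, and choose $x\in L$.
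\end{step}

The instance $\Theta'$ has no large central domain, so Steps~\ref{StepMin}--\ref{StepYes} apply to it.

\begin{step}\label{StepProject}
Compute the projection of the solution set of $\Theta'$ onto $x$. If it is empty, answer ``no''. If it is a proper subset of $D_x/\mu_{D_x}$, restrict $D_x$ to its preimage and return to Step~\ref{StepStart}.
\end{step}

Since $D_x$ is not Maltsev, we can choose $f$ and $v\in D_x$ so that the idempotent map $u\mapsto f(u,v)$ is not the identity on $D_x$. This map is then not surjective.

\begin{step}\label{StepRetract}
Find a solution $s$ of $\Theta'$ with $v\in s_x$. Retract $\Theta$ using $f$ and $s$, and return to Step~\ref{StepStart}.
\end{step}

Let $n$ be the number of variables. Each return to Step~\ref{StepStart} lowers the number of large domains. Each return to Step~\ref{StepMin} deletes one of the $O(n^2)$ tuples of the relations $\rho_{xy}$. There are $O(n)$ factors, so the algorithm makes polynomially many calls of smaller level, each of polynomial size. The recursion has depth at most $N$, hence the running time is polynomial.

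\section{Correctness of the Algorithm}\label{Correctness}

\subsection{Known results}\label{Known}

A finite idempotent algebra is \emph{Taylor} if no quotient of a subalgebra is a two-element algebra whose operations are all projections. Algebras with a WNU term operation are Taylor. A Taylor algebra is \emph{minimal Taylor} if no proper reduct of its clone is Taylor.

\begin{thm}[{\cite[Chapters 2, 4, 5 and 9]{HM}}]\label{HM}\leavevmode
\begin{enumerate}
\item There is a term $d_0$ such that $d_0(u,v,v)=d_0(v,v,u)=u$ whenever $u,v$ are related by an abelian congruence of an algebra in $\mathcal V$.
\item An abelian Taylor algebra is an affine module: for some abelian group structure, its operations are affine and $x-y+z$ is a term operation.
\item A finite algebra with a nonabelian monolith $\mu$ has distinct $\mu$-related elements $0,1$ and a binary polynomial acting on $\{0,1\}$ as the meet. Moreover, any two distinct $\mu$-related elements are mapped onto $\{0,1\}$ by some unary polynomial.
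\end{enumerate}
\end{thm}

\begin{thm}[\cite{BK}]\label{cyclic}
For each prime $p>|B|$, a Taylor algebra $B$ has a $p$-ary term operation that is invariant under cyclic shifts of its arguments.
\end{thm}

Item~1 of the next theorem is Zhuk's refinement of the Absorption Theorem of~\cite{BK}, and item~2 is his theorem on centers.

\begin{thm}[{\cite[Sections 4 and 5]{BBBKZ}}]\label{absorption}
Every Taylor algebra has a minimal Taylor reduct. Let $B,S$ be obtained from one minimal Taylor algebra by finite powers, subalgebras and quotients, and let $\rho\le S\times B$ be subdirect.
\begin{enumerate}
\item If $\rho$ is linked and neither $S$ nor $B$ has a proper absorbing subuniverse, then $\rho=S\times B$.
\item If $S$ has no proper absorbing subuniverse, then $\{b\in B\mid\rho[b]=S\}$ is empty or absorbs $B$.
\item If $C$ absorbs $B$, then $(C\times B)\cup(B\times C)$ is a subuniverse of $B^2$.
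\end{enumerate}
\end{thm}

\begin{thm}\label{Complexity}\leavevmode
\begin{enumerate}
\item \cite{BD} Fix an operation $d$ on a finite set with $d(u,v,v)=d(v,v,u)=u$. The CSP over all relations preserved by $d$ is solvable in polynomial time.
\item \cite{BJK,MM} If no WNU preserves a finite language $\Gamma$, then $\CSP(\Gamma)$ is NP-hard.
\end{enumerate}
\end{thm}

\subsection{Stable elements}

Everything we need about stable elements is contained in the following theorem. In it, a tuple is called stable if all its coordinates are stable.

\begin{thm}\label{stable}
One can designate a nonempty set of \emph{stable} elements in every algebra of $\mathcal V$ so that the following hold.
\begin{itemize}
\item[(S1)] Surjective homomorphisms send stable elements to stable elements. If $\rho$ is subdirect and $a$ is a stable tuple in a projection of $\rho$, then $a$ is a stable element of that projection and extends to a stable tuple of $\rho$.
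\item[(S2)] Let $\rho\le B_1\times B_2\times B_3$ be subdirect, and let $a\notin\rho$ be a stable tuple with $(a_i,a_j)\in\proj_{i,j}\rho$ for all $i,j$. Then $a_1$ and $(a_2,a_3)$ are not linked in $\rho\le B_1\times\proj_{2,3}\rho$.
\item[(S3)] Let $B$ be linear, let $\rho\le B\times C$ be subdirect with a fork in $B$, and let $b\in B$, $c\in C$ be stable. If $\rho[c]$ meets the $\mu_B$-class of $b$, then $(b,c)\in\rho$.
\end{itemize}
\end{thm}

Choose terms defining a minimal Taylor reduct of the product of all members of $\mathcal K$, and interpret them in every algebra of $\mathcal V$. Relations, homomorphisms and abelian congruences remain such in the reducts. In the rest of this subsection we work with the reducts, and with their products, subalgebras and quotients. Theorem~\ref{absorption} applies to all of these.

Call an algebra $S$ \emph{bare} if $|S|>1$, it is simple, and it has no proper absorbing subuniverse. A \emph{reduction} of $B$ is either
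\begin{itemize}
\item an absorbing subuniverse of $B$, possibly $B$ itself, or
\item a set $\pi^{-1}(s)$, where $\pi$ is a homomorphism of $B$ onto a bare algebra.
\end{itemize}
A \emph{chain} is a sequence $B=B_0\supseteq\dots\supseteq B_k$ in which every term is a reduction of the previous one. Its terms are called \emph{stable} in $B$, and an element $b$ is stable if $\{b\}$ is.

Stability is transitive, and chains pull back along surjective homomorphisms. If $|B|>1$ and $B$ has no proper absorbing subuniverse, then its simple quotients are bare. So every nontrivial algebra has a proper reduction, and every algebra has a stable element.

\begin{lem}\label{chains}\leavevmode
\begin{enumerate}
\item If $\pi$ maps $B$ onto a bare algebra $S$ and $C$ is a reduction of $B$, then $\pi(C)$ is $S$ or a singleton.
\item If $B=B_0\supseteq\dots\supseteq B_k$ is a chain and a stable subset $C$ of $B$ meets $B_k$, then the sets $C\cap B_i$ form a chain. In particular, a nonempty intersection of two stable subsets is stable in each of them.
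\end{enumerate}
\end{lem}

\begin{proof}
1. If $C$ absorbs $B$, then $\pi(C)$ absorbs $S$ and so equals $S$. Otherwise $C$ is a fibre of a map $\pi'$ onto a bare algebra $S'$. Consider $\{(\pi(b),\pi'(b))\mid b\in B\}\le S\times S'$. If this relation has no fork in $S$, then $\pi(C)$ is a singleton. If it has one, it is linked because $S$ is simple, and so it is full by Theorem~\ref{absorption}(1).

2. If two reductions $C,C'$ of an algebra meet, then $C\cap C'$ is a reduction of $C$. This is clear when $C'$ is absorbing, and it follows from item~1 otherwise. Now take a chain $(C_j)$ ending in $C$. By induction on $i+j$, both $B_{i+1}\cap C_j$ and $B_i\cap C_{j+1}$ are reductions of $B_i\cap C_j$.
\end{proof}

\begin{lem}\label{center}
Suppose $S$ is bare and $\rho\le S\times B$ is subdirect with a fork in $S$. Then $Z=\{b\mid\rho[b]=S\}$ absorbs $B$ and contains all stable elements of $B$.
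\end{lem}

\begin{proof}
We use induction on $|B|$. The relation $\rho$ is linked, so $Z=B$ if $B$ has no proper absorbing subuniverse. Assume that $B$ has one.

Let $C\subsetneq B$ absorb $B$ with a term $f$. The neighbours of $C$ form an absorbing subuniverse of $S$, so $\rho\cap(S\times C)$ is subdirect. We claim that it has a fork in $S$. Take $s\ne s'$ with a common neighbour $b\in B$, and let $c,c'\in C$ be neighbours of $s,s'$ respectively. In the sequence
$$s,\quad f(s,s,s'),\quad f(s,s',s'),\quad s'$$
consecutive terms have the common neighbours $f(c,c,b)$, $f(c,b,c')$ and $f(b,c',c')$, all in $C$. Some two consecutive terms differ, which proves the claim. By induction, $Z$ contains the stable elements of $C$.

Thus $Z\ne\varnothing$, and $Z$ absorbs $B$ by Theorem~\ref{absorption}(2). It therefore maps onto every bare quotient of $B$, so it meets every reduction $C$ of the second kind. For such $C$ the relation $\rho\cap(S\times C)$ is again subdirect with a fork, and induction applies. Finally, every stable element of $B$ is stable in some proper reduction.
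\end{proof}

\begin{lem}\label{image}
If $h\colon G\to B$ is a surjective homomorphism and $g$ is stable in $G$, then $h(g)$ is stable in $B$.
\end{lem}

\begin{proof}
We use induction on $|G|$, the case $|G|=1$ being trivial. Let $g$ be stable in a proper reduction $C$ of $G$. Then $h(g)$ is stable in $h(C)$. If $C$ absorbs $G$, then $h(C)$ absorbs $B$ and we are done.

Otherwise $C=\pi^{-1}(s)$ for a map $\pi$ onto a bare algebra $S$. Put $\rho=\{(\pi(u),h(u))\mid u\in G\}\le S\times B$, so that $h(C)$ is the set of neighbours of $s$. If $\rho$ has no fork in $S$, then $h(C)$ is a reduction of $B$. If it has one, the set $Z$ of Lemma~\ref{center} absorbs $B$ and lies in $h(C)$. The same lemma applied to $\rho\cap(S\times h(C))$ shows that $Z$ absorbs $h(C)$ and contains $h(g)$. By Lemma~\ref{chains}(2), $h(g)$ is stable in $Z$, and hence in $B$.
\end{proof}

\begin{lem}\label{link}
Let $\rho\le B\times C$ be subdirect, and let $B=B_0\supseteq\dots\supseteq B_k=\{b\}$ be a chain. Suppose $c\in C$ is stable and linked to $b$, but $(b,c)\notin\rho$. If $i$ is the least index with $\rho[c]\cap B_i=\varnothing$, then $B_i$ absorbs $B_{i-1}$.
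\end{lem}

\begin{proof}
Suppose not. Then $B_i$ is a fibre of a homomorphism $\pi$ of $G=B_{i-1}$ onto a bare algebra $S$. Call a subdirect relation $\eta\le B\times C'$ \emph{mixing} if two elements of $G$ with different images under $\pi$ have a common neighbour in $\eta$. We claim:
\begin{equation}\label{mixing}
\text{if $\eta$ is mixing, $c'$ is stable and $\eta[c']\cap G\ne\varnothing$, then $\pi(\eta[c']\cap G)=S$.}
\end{equation}
Indeed, the preimages of $G$ and of $c'$ are stable subsets of $\eta$, and they meet. So $\eta'=\eta\cap(G\times C')$ has a stable element with second coordinate $c'$. By Lemma~\ref{image}, $c'$ is stable in $\proj_2\eta'$. Now Lemma~\ref{center}, applied to the image of $\eta'$ in $S\times\proj_2\eta'$, gives~\eqref{mixing}.

Since $\rho[c]$ meets $G$ and misses $B_i$, the relation $\rho$ is not mixing. Let $\eta_1\le B^2$ consist of the pairs with a common neighbour in $\rho$, and put $\eta_{j+1}=\eta_j\circ\eta_j$. These relations are reflexive and symmetric, and $\eta_1\cap G^2\subseteq\ker\pi$. If $\eta_j\cap G^2\subseteq\ker\pi$, then \eqref{mixing} with $c'=b$ shows that $\eta_j$ is not mixing. This says that $\eta_{j+1}\cap G^2\subseteq\ker\pi$.

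Hence linked elements of $G$ have the same image under $\pi$. But $b\in B_i$ is linked to the elements of $\rho[c]\cap G$, which lie outside $B_i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
(S1) The first claim is Lemma~\ref{image}. The tuples of $\rho$ that extend $a$ form a nonempty intersection of stable subsets, so one of them is a stable element of $\rho$. All its projections are stable by Lemma~\ref{image}.

(S2) Suppose $a_1$ and $(a_2,a_3)$ are linked. For $t=1,2,3$, pull a chain ending in $\{a_t\}$ back to a chain $(G^t_j)_j$ in $\rho$, with last term $F^t$. The sets $F^1,F^2,F^3$ meet pairwise but have no common element. Let $i$ be least with $G^1_i\cap F^2\cap F^3=\varnothing$. The pair $(a_2,a_3)$ is stable in $\proj_{2,3}\rho$ by (S1), so Lemma~\ref{link} shows that $G^1_i$ absorbs $G^1_{i-1}$.

Choose a minimal pair $(j,k)$ with $G^1_i\cap G^2_j\cap G^3_k=\varnothing$. Then $j,k\ge1$. Put
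$$G=G^1_{i-1}\cap G^2_{j-1}\cap G^3_{k-1},\quad C_1=G\cap G^1_i,\quad C_2=G\cap G^2_j,\quad C_3=G\cap G^3_k.$$
The sets $C_1,C_2,C_3$ meet pairwise but have no common element. They are reductions of $G$ by Lemma~\ref{chains}(2), and $C_1$ absorbs $G$.

Suppose $C_2=\pi^{-1}(s)$ for a map $\pi$ of $G$ onto a bare algebra. By Lemma~\ref{chains}(1), $\pi(C_3)$ has no proper absorbing subuniverse. As $C_1\cap C_3$ absorbs $C_3$, we get $\pi(C_1\cap C_3)=\pi(C_3)\ni s$, which gives a common element. So $C_2$ absorbs $G$, and by symmetry so does $C_3$.

Take a cyclic term of $G$ of prime arity $p\ge5$, and write $p=n_1+n_2+n_3$ with all $n_t\le p/2$. Choose $g_t$ in the intersection of the two sets other than $C_t$. Let $g$ be the value of the cyclic term on $n_1$ copies of $g_1$, followed by $n_2$ copies of $g_2$ and $n_3$ copies of $g_3$. In every position, either this tuple or its cyclic shift by $n_t$ has an entry from $C_t$. Theorem~\ref{absorption}(3) gives $(g,g)\in(C_t\times G)\cup(G\times C_t)$. Thus $g$ lies in all three sets, a contradiction.

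(S3) Let $K$ be the class of $b$ modulo the monolith $\mu_B$ of the original algebra. Being linked is a nonzero congruence of that algebra, so it contains $\mu_B$, and $b$ is linked to $c$. The set $K$ is stable, as the preimage of the stable element $b/\mu_B$. By Lemma~\ref{chains}(2), some chain ending in $\{b\}$ passes through $K$.

If $(b,c)\notin\rho$, Lemma~\ref{link} gives a subalgebra $G\subseteq K$ with a proper absorbing subuniverse $H$. The algebra $G$ is abelian, hence an affine module, and we may take its zero in $H$. If $f$ witnesses the absorption, then every $u\in G$ satisfies $u=f(u,0,0)+f(0,u,0)+f(0,0,u)\in H$. This is a contradiction.
\end{proof}

\subsection{Bridges and critical tuples}

We now return to the original algebras. Let $B_1,B_2$ be subdirectly irreducible. For a 4-ary relation $\delta\le\mu_{B_1}\times\mu_{B_2}$ put $\widetilde\delta=\{(u_1,u_2)\mid(u_1,u_1,u_2,u_2)\in\delta\}$. We call $\delta$ a \emph{bridge} if $\widetilde\delta$ is subdirect, every $(u_1,v_1,u_2,v_2)\in\delta$ satisfies $u_1=v_1\Leftrightarrow u_2=v_2$, and some tuple of $\delta$ has $u_1\ne v_1$.

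\begin{lem}\label{bridge}
Let $\delta$ be a bridge.
\begin{enumerate}
\item If $\widetilde\delta$ has a fork in $B_i$, then $B_i$ is linear.
\item If $B_1$ and $B_2$ are linear, then $\widetilde\delta$ aligns $\zeta_{B_1}$ and $\zeta_{B_2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The relations $E_1=\proj_{1,2}\delta$ and $E_2=\proj_{3,4}\delta$ are reflexive and differ from equality. For $(b_1,b_2)\in\widetilde\delta$, apply a term $t$ to $(b_1,b_1,b_2,b_2)$ and to arbitrary further tuples of $\delta$. This gives
$$t(b_1,\bar u_1)=t(b_1,\bar v_1)\iff t(b_2,\bar u_2)=t(b_2,\bar v_2).$$
Every pair from $E_1$ or $E_2$ is part of a tuple of $\delta$, so $\widetilde\delta$ aligns $\zeta(E_1)$ and $\zeta(E_2)$.

1. By alignment, a fork in $B_i$ belongs to $\zeta(E_i)$, so $\mu_{B_i}\subseteq\zeta(E_i)$. Suppose $B_i$ is not linear, and take $0,1,\wedge$ from Theorem~\ref{HM}(3). As $E_i$ is closed under polynomials, it contains $(0,1)$ or $(1,0)$. But $0\wedge0=0\wedge1$ and $1\wedge0\ne1\wedge1$, so $(0,1)\notin\zeta(E_i)$, a contradiction.

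2. Applying $d_0$ to $(u,u),(u,v),(v,v)$ shows that $E_i$ is symmetric. Applying it to $(u,v),(v,v),(v,v')$ shows that $E_i$ is transitive. So $E_i$ is a nonzero congruence contained in $\mu_{B_i}$, that is, $E_i=\mu_{B_i}$.
\end{proof}

\begin{lem}\label{critical}
Suppose $n\ge3$ and a subdirect relation $\rho\le B_1\times\dots\times B_n$ has a stable critical tuple $a$. Then $\rho$ has no fork at any coordinate, every $B_i$ is linear, and $\proj_{i,j}\rho$ aligns $\zeta_{B_i}$ and $\zeta_{B_j}$.
\end{lem}

\begin{proof}
For each $i$, some tuple of $\rho$ differs from $a$ only at $i$; let $r_i$ be its $i$-th entry. Group the coordinates as $1$, $2$ and the rest. By (S1) and (S2), $a_1$ is not linked to $(a_2,\dots,a_n)$. If there were a fork at coordinate $1$, being linked would be a nonzero congruence of $B_1$, and criticality would link them. So there is no fork at coordinate $1$, and likewise at any other coordinate.

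Hence $r_i$ is unique, and $(a_i,r_i)$ lies in every nonzero congruence of $B_i$. Thus $B_i$ is subdirectly irreducible and $(a_i,r_i)\in\mu_{B_i}$. Put
$$\delta=\{(u_1,v_1,u_2,v_2)\in\mu_{B_1}\times\mu_{B_2}\mid\exists\bar z\colon(u_1,u_2,\bar z),(v_1,v_2,\bar z)\in\rho\}.$$
This is a bridge, because $\rho$ has no forks, $\widetilde\delta=\proj_{1,2}\rho$, and $(r_1,a_1,a_2,r_2)\in\delta$. Since $n\ge3$, the relation $\widetilde\delta$ contains $(a_1,a_2)$ as well as $(r_1,a_2)$ and $(a_1,r_2)$. So it has forks in both $B_1$ and $B_2$, and Lemma~\ref{bridge} applies. The same argument works for every pair of coordinates.
\end{proof}

\begin{lem}\label{quotient}
Suppose $\rho$ is subdirect, $a\notin\rho$ is a stable tuple, and $(a_i,a_j)\in\proj_{i,j}\rho$ for all $i,j$. Then we can project onto some $n\ge3$ coordinates and factor them by congruences so that the image of $a$ is a stable critical tuple for the image of $\rho$. The quotients are linear.
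\end{lem}

\begin{proof}
Choose a maximal family of congruences, one for each coordinate, modulo which $a$ is still outside $\rho$. Drop the coordinates that become trivial. At least three remain, by the assumption on pairs. The image of $a$ is critical by maximality and stable by (S1). The quotients are linear by Lemma~\ref{critical}.
\end{proof}

\subsection{Building a solution}\label{Building}

Fix a $(2,3)$-minimal instance $\Theta$.

\begin{lem}\label{obstruction}
Let $J$ be closed, let $P\le\prod_{q\in J}D_q$ be exact, and let $a\notin P$ be a stable consistent tuple on $J$. Then there is a set $Q\subseteq J$ of at least three linear factors of one type such that $a|_Q$ is critical for $\proj_QP$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{quotient}. A subdirectly irreducible quotient of $D_q$ is $D_{q'}$ for a factor $q'\in J$ equal to or below $q$. In $a$ and in every tuple of $P$, the value at $q'$ is the image of the value at $q$. The factors obtained are distinct, since in a critical tuple each coordinate can be changed alone. They have one type by Lemma~\ref{critical} and exactness.
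\end{proof}

Let $J$ and $J\cup\{y\}$ be closed, where $y\notin J$, and let $s\in\Sol(J)$. Denote by $K(s)$ the set of elements of $D_y$ whose images at all factors below $y$ agree with $s$. This set is nonempty because $s$ satisfies the unary constraints. It is a single $\mu_y$-class, because $\mu_y$ is the intersection of the kernels of the maps from $D_y$ to the factors below $y$.

Let $C$ be a constraint containing the variable of $y$. We say that $u\in D_y$ \emph{fits} $C$ at $s$ if $(s,u)$ satisfies the image of $C$ in $\Theta_{J\cup\{y\}}$. Some element fits $C$, and all such elements lie in $K(s)$. Taking for $C$ the constraint joining $q$ and $y$, we obtain:
\begin{equation}\label{neighbour}
\text{for every $q\in J$ there is $u\in K(s)$ with $(s_q,u)\in\rho_{qy}$.}
\end{equation}

\begin{lem}\label{nonlinear}
Let $J$ and $y$ be as above. If $y$ is not linear, then every stable tuple $s\in\Sol(J)$ extends to a stable tuple of $\Sol(J\cup\{y\})$.
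\end{lem}

\begin{proof}
Consider the subdirect relation
$$T=\Bigl\{t\in\prod_{q\in J}D_q\Bigm|\exists u\in D_y\ \forall q\in J\colon(t_q,u)\in\rho_{qy}\Bigr\}.$$
Its binary projections contain those of $s$, since $\rho_{qq'}\subseteq\rho_{qy}\circ\rho_{yq'}$.

Suppose $s\notin T$. Lemmas~\ref{quotient} and~\ref{critical} give linear factors $q_1,\dots,q_n\in J$, possibly with repetitions, such that
$$T'=\{(t_1,\dots,t_n)\mid\exists u\ \forall i\colon(t_i,u)\in\rho_{q_iy}\}$$
has no forks and omits $(s_{q_1},\dots,s_{q_n})$. A fork of $\rho_{q_iy}$ in $D_{q_i}$ would give a fork of $T'$. So $\rho_{q_iy}$ is the graph of a surjective homomorphism $h_i\colon D_y\to D_{q_i}$. It is not injective, because $q_i$ is linear and $y$ is not. Hence $h_i$ is constant on $K(s)$, with value $s_{q_i}$ by~\eqref{neighbour}. Any $u\in K(s)$ now witnesses $(s_{q_1},\dots,s_{q_n})\in T'$, a contradiction.

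Thus $s\in T$, and by (S1) the witness $u$ can be chosen stable. The tuple $(s,u)$ is stable and consistent. The image of every constraint is exact. So if $(s,u)$ violated one of them, Lemma~\ref{obstruction} would show that it does so on a set of linear factors. That set omits $y$, contrary to $s\in\Sol(J)$.
\end{proof}

The next lemma is the key to the proof. It says that an obstruction of type $\tau$, in whichever exact subinstance it appears, is already present in $\Theta_{U_\tau}$.

\begin{lem}\label{type}
Let $U$ be closed and exact, and let $Q\subseteq U$ consist of at least three factors of type $\tau$. If a stable tuple $a$ is critical for $\proj_Q\Sol(U)$, then $a\notin\proj_Q\Sol(U_\tau)$.
\end{lem}

\begin{proof}
Choose a minimal closed set $V$ with $Q\subseteq V\subseteq U$ and $a\notin\proj_Q\Sol(V)$. It suffices to show that every factor $y\in V$ that is not below another member of $V$ has type $\tau$, for then $V\subseteq U_\tau$.

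We may assume $y\notin Q$. Put $J=V\setminus\{y\}$. Both $V$ and $J$ are exact. By the minimality of $V$ and (S1), $a$ extends to a stable tuple of $\Sol(J)$. That tuple does not extend to $\Sol(V)$, so $y$ is linear by Lemma~\ref{nonlinear}.

Fix $q\in Q$. List the constraints containing the variable of $y$ as $C_1,\dots,C_\ell$, where $C_1$ is the one joining $q$ and $y$. Let $P_j$ be the set of tuples $s|_Q$, over all $s\in\Sol(J)$ at which a single element fits all of $C_1,\dots,C_j$. Then
$$\proj_Q\Sol(J)=P_1\supseteq\dots\supseteq P_\ell=\proj_Q\Sol(V)\supseteq\proj_Q\Sol(U),$$
so $a\in P_j\setminus P_{j+1}$ for some $j$. The tuple $a$ is critical for $P_{j+1}$. By Lemma~\ref{critical}, $P_{j+1}$ has no forks.

Define $\delta\le\mu_q\times\mu_y$ to consist of the tuples $(v,v',u,u')$ for which there is $s\in\Sol(J)$ such that
\begin{itemize}
\item $u$ fits $C_1,\dots,C_j$ at $s$, and $u'$ fits $C_{j+1}$ at $s$;
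\item $s_q=v$, and replacing $v$ by $v'$ in $s|_Q$ gives a tuple of $P_{j+1}$.
\end{itemize}
This relation has four properties.
\begin{itemize}
\item[(a)] If $(v,v',u,u)\in\delta$, then $v=v'$. Indeed, in this case $s|_Q\in P_{j+1}$, and $P_{j+1}$ has no forks.
\item[(b)] If $(v,u)\in\rho_{qy}$, then $(v,v,u,u)\in\delta$, because $V$ is exact. In particular, $\delta$ is subdirect.
\item[(c)] If $(v,v',u,u')\in\delta$, then $(v,u)\in\rho_{qy}$, because $u$ fits $C_1$.
\item[(d)] $\delta$ contains a stable tuple $(a_q,r,b,b')$ with $r\ne a_q$. To see this, let $r$ be the unique value whose substitution for $a_q$ puts $a$ into $P_{j+1}$. It is $\mu_q$-related to $a_q$ by criticality, and it is stable by (S1). Since $a\in P_j$, we have $(a_q,r)\in\proj_{1,2}\delta$, and (S1) provides $b$ and $b'$.
\end{itemize}

Suppose $(v,v,u,u')\in\delta$ with $u\ne u'$. By (c) and (b), also $(v,v,u,u)\in\delta$, so $\delta$ has a fork at the last coordinate. Apply (S3) to this coordinate, with the stable elements $b\in D_y$ and $(a_q,r,b)\in\proj_{1,2,3}\delta$. We get $(a_q,r,b,b)\in\delta$, contrary to (a).

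Therefore $\delta$ is a bridge, and $\widetilde\delta=\rho_{qy}$. By Lemma~\ref{bridge}(2), $y$ has the same type as $q$.
\end{proof}

\begin{thm}\label{solution}
If $\Theta$ is $(2,3)$-minimal and $U_\tau$ is exact for every type $\tau$, then $\Theta$ has a solution.
\end{thm}

\begin{proof}
Call a stable consistent tuple $a$ on a closed set $J$ \emph{good} if, for every type $\tau$, its restriction to $J\cap U_\tau$ extends to a tuple of $\Sol(U_\tau)$. The empty tuple is good.

Every good tuple belongs to $\Sol(J)$. Otherwise, by Lemma~\ref{obstruction}, it would violate some constraint on factors of a single type $\tau$, and so it could not extend to $\Sol(U_\tau)$.

Let $a$ be good on $J$, and let $y\notin J$ be a factor for which $J'=J\cup\{y\}$ is closed. We extend $a$ to a good tuple $a'=(a,b)$ on $J'$.

\emph{Choice of $b$.} If $y$ is not linear, take the stable consistent extension from Lemma~\ref{nonlinear}. If $y$ is linear of type $\tau$, use (S1) to extend $a|_{J\cap U_\tau}$ to a stable tuple $s\in\Sol(U_\tau)$, and put $b=s_y$. Then $b\in K(a)$.

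In the second case we must check that $(a_q,b)\in\rho_{qy}$ for all $q\in J$. If $\rho_{qy}$ has a fork in $D_y$, this follows from \eqref{neighbour} and (S3). Otherwise $\rho_{qy}$ is the graph of a homomorphism of $D_q$ onto $D_y$. Its kernel defines a factor $q'$, equal to or below $q$, such that $\rho_{q'y}$ is the graph of an isomorphism. Then $q'\in J$ has type $\tau$, so $(a_{q'},b)=(s_{q'},s_y)\in\rho_{q'y}$. Hence $(a_q,b)\in\rho_{qy}$.

\emph{The tuple $a'$ is good.} Suppose that for some type $\tau'$ the restriction of $a'$ to $J'\cap U_{\tau'}$ does not extend to $\Sol(U_{\tau'})$. Lemma~\ref{obstruction} gives a set $Q\subseteq J'\cap U_{\tau'}$ of at least three linear factors of one type such that $a'|_Q$ is critical for $\proj_Q\Sol(U_{\tau'})$. Since $a$ is good, $y\in Q$. So $y$ is linear, and all factors in $Q$ have its type $\tau$. By Lemma~\ref{type}, $a'|_Q\notin\proj_Q\Sol(U_\tau)$. But $a'|_Q=s|_Q$ by the choice of $b$, a contradiction.

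Adding the factors one by one, we obtain a tuple of $\Sol(F)$, where $F$ is the set of all factors. By the unary constraints, the values at the factors of a variable $x$ are the images of one element of $D_x$. This element is unique, because $D_x$ embeds in the product of its subdirectly irreducible quotients. These elements form a solution of $\Theta$.
\end{proof}

\subsection{Proof of the main theorem}\label{Final}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose an $m$-ary WNU $w$ preserves $\Gamma$. Put $N=|A|$, $M=N!$ and $g(x)=w(x,\dots,x)$. The map $g^M$ is idempotent and preserves $\Gamma$. So an instance has a solution if and only if it has one with values in $A'=g^M(A)$. The operation $w'=g^{2M-1}\circ w$ is an idempotent WNU on $A'$, and it preserves the restrictions of the relations of $\Gamma$ to $A'$.

Restrict the instance to $A'$. Remove repeated variables from each constraint by keeping the tuples that respect the repetitions and projecting. All domains are now $(A';w')\in\mathcal K$. The algorithm of Section~\ref{Algorithm}, whose Step~\ref{StepYes} is justified by Theorem~\ref{solution}, solves the instance in polynomial time.

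For the other half, fix a prime $p>|A|$. Any language with a WNU has a $p$-ary one, namely $c(g^M(x_1),\dots,g^M(x_p))$, where $c$ is a cyclic term of the corresponding algebra $(A';w')$. Suppose no WNU preserves $\Gamma$. There are only finitely many $p$-ary operations on $A$, so some finite $\Gamma_0\subseteq\Gamma$ has no $p$-ary WNU, and hence no WNU at all. By Theorem~\ref{Complexity}(2), $\CSP(\Gamma_0)$ is NP-hard. Since $\CSP(\Gamma)$ contains this problem and lies in NP, it is NP-complete.
\end{proof}

\end{document}
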